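# The Steklov spectrum determines neither the Euclidean ball nor the number of boundary components

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, every compact connected manifold with boundary $S^{n-1}$ carries a smooth metric with exactly the Steklov spectrum of the Euclidean unit ball. On the ball itself there are nonflat, conformally Euclidean examples arbitrarily close to the flat metric. We also construct connected Steklov isospectral manifolds with different numbers of boundary components. This answers a question of Girouard and Polterovich and a question of Girouard, Parnovski, Polterovich and Sher.

## 1. Introduction

The Steklov spectrum of a compact Riemannian manifold is the spectrum, with multiplicities, of its Dirichlet-to-Neumann operator.

**Known results on the ball.** Polterovich and Sher [PS] proved that the spectrum determines the ball among domains in $\mathbb R^3$ with connected boundary. Speciel [S] extended this to all smooth Euclidean domains in all dimensions. Wang and Yun [WY] proved rigidity of geodesic balls among three-manifolds of the same constant curvature, with a radius restriction in positive curvature. Uniqueness also holds for radial conformal factors [DKN].

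**Known results on the boundary.** For surfaces, the spectrum determines the number and lengths of the boundary components [GPPS]. That paper asks whether Steklov isospectral manifolds can have boundaries that are not Laplace isospectral. Open Problem 1 of [GP] asks whether the number of boundary components is a Steklov invariant in dimension at least three.

**Known constructions.** Isospectral examples have come from cylinders, Sunada's method and torus actions [GPPS, GHW], including the recent planar examples of Hu, Shi and Tang [HST]. Jammes [J] prescribed any *finite* part of the spectrum in a conformal class.

We control the *entire* spectrum by a conformal change. All manifolds and metrics are $C^\infty$.

**Theorem A.** *Let $n\ge3$, $m\in\mathbb N$ and $\delta>0$. There is $\rho\in(0,\frac12)$ with the following property. Let $(M,g)$ be any compact connected Riemannian $n$-manifold whose boundary has a collar isometric to the Euclidean shell $\{\rho\le|x|\le1\}$, with $\partial M=\{|x|=1\}$. Then there is $f\in C_c^\infty(\{\rho<|x|<\frac12\})$ with $\|f\|_{C^m}<\delta$ such that $(M,(1+f)^{4/(n-2)}g)$ is Steklov isospectral to the Euclidean unit ball.*

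The topology and the metric beyond the collar are arbitrary and are left unchanged. So the isospectral set of the ball contains infinitely many topological types and metrics of arbitrarily large volume. Taking for $g$ a small conformal bump in $\{|x|<\rho\}$ shows that the ball is not even locally determined in its conformal class. In particular, the curvature and symmetry hypotheses in the results above cannot simply be dropped.

**Theorem B.** *For every $n\ge3$ and $J\ge1$ there are $J+1$ mutually Steklov isospectral compact connected Riemannian $n$-manifolds whose numbers of boundary components are pairwise different. All boundary components are round spheres. For $n=3$ and $J=1$ the numbers are $10$ and $16$.*

These boundaries are not Laplace isospectral, because their Laplacians have kernels of different dimensions. Thus Theorem B settles both questions.

**Idea of the proof.** A tiny smooth inclusion can imitate any sufficiently weak point interaction of high order. A layer of such inclusions transmits a compressed copy of the high-frequency eigenfunctions deep into the manifold, almost without moving the eigenvalues. A further inclusion placed there acts on the copy and corrects all eigenvalues up to a given frequency. We repeat this at increasing frequencies.

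We use several classical ideas: Schur reduction, Blaschke–Potapov products, the $\bar\partial$ approach to the corona problem [H], quantitative Runge approximation by duality (compare [RS]), and approximation of networks by manifolds (compare [CdV]).

## 2. A prescription theorem and its consequences

### Models

Take disjoint copies $B_i=\{|x|\le R_i\}$, $1\le i\le b$, of Euclidean balls, with $R_i\in\{\frac12,1,2\}$. Let $\Sigma_i=\partial B_i$ have area $w_i$, and let $\Sigma=\bigsqcup\Sigma_i$. A *model* is one of the following.

* The ball: $b=1$, $R_1=1$, $a_1=0$.
* Positive numbers $a_i\in\frac12\mathbb Z$ and a finite tree of resistors with leaves $\Sigma_i$. The edge at $\Sigma_i$ leads to an interior vertex and has resistance at least $1/(a_iw_i)$.

On $B_i\setminus\{0\}$ define the depth $t$, a harmonic function $c\ge 1$, and a metric $g_0$ by
$$t=R_i\log\frac{R_i}{|x|},\qquad c=1+\frac{a_iR_i}{n-2}\Big(\frac{R_i^{n-2}}{|x|^{n-2}}-1\Big),\qquad g_0=c^{4/(n-2)}dx^2 .$$
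The energy of $u$ is $\int c^2|\nabla u|^2dx$, and $u$ is $g_0$-harmonic exactly when $cu$ is harmonic. If $a_i>0$, the shell between $|x|$ and $R_i$ has resistance $(1-1/c(x))/(a_iw_i)<1/(a_iw_i)$.

For $L>0$ put $\Omega=\{0\le t\le L+4\}$ and $S=\{t=L+4\}$. Define a form $\mathcal E_0$ on $H^{1/2}(S)$ as the orthogonal sum of two parts.

* On functions of mean zero on each component, it is the energy of the inward extension $u$ for which $cu$ is harmonic across the origins.
* On locally constant functions, it is the network energy, after the resistance of $\Omega\cap B_i$ is subtracted from the edge at $\Sigma_i$. For the ball this part is zero.

The model Steklov problem is that of $\int_\Omega c^2|\nabla u|^2+\mathcal E_0(u|_S)$ relative to $L^2(\Sigma)$. Its spectrum does not depend on $L$. Spherical harmonics of degree $k\ge1$ on $\Sigma_i$ have eigenvalue $a_i+k/R_i$. The remaining eigenfunctions are the constants and $b-1$ orthonormal locally constant functions $\psi_l$. We assume these can be chosen so that:

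**(H)** The functions $\psi_l^2$ are linearly independent, and distinct $\psi_l$ with the same eigenvalue have disjoint supports.

Let $H_s$ be the eigenspace for a model eigenvalue $s>0$. A *splitting* is a family of orthogonal decompositions $H_s=H_{s,0}\oplus H_{s,1}\oplus\cdots$ into a bounded number of pieces. Each piece must be a line $\mathbb R\psi_l$ or consist of spherical harmonics of positive degree on one $\Sigma_i$.

**Theorem 2.1.** *There are numbers $\eta(s)>0$, depending only on $s$, $n$ and a parameter $\lambda_0$, with the following property. Fix a model satisfying (H), a splitting, $m$ and $\delta$. For every sufficiently large $\lambda_0$ there are $L,e_0>0$ such that the following holds.*

*Let $(M,g)$ be compact and connected and contain $(\Omega,g_0)$ as a collar of $\partial M=\Sigma$. Let $\mathcal E$ be the form on $H^{1/2}(S)$ giving the least energy of an extension to $M\setminus\Omega$. If $\|\mathcal E-\mathcal E_0\|\le e_0$, there is a smooth $f$ supported in $\{1\le t\le L+2\}$, with $\|f\|_{C^m}<\delta$, such that the nonzero Steklov eigenvalues of $(1+f)^{4/(n-2)}g$ are exactly the numbers $s+j\eta(s)$, with multiplicities $\dim H_{s,j}$.*

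### Proof of Theorem A

For any model, suppose that the collar continues with metric $g_0$ down to $|x|=\rho$. Let $\mathcal E^N$ and $\mathcal E^D$ be the least energies of extensions to the added shells, with free and with zero values at $|x|=\rho$ respectively. Then $\mathcal E^N\le\mathcal E\le\mathcal E^D$.

By separation of variables, both bounds converge in norm to $\mathcal E_0$ on mean-zero functions as $\rho\to0$. Cauchy–Schwarz for $\mathcal E-\mathcal E^N\ge0$ shows that the cross terms with locally constant functions tend to zero, provided $\mathcal E$ stays bounded on the latter. So it suffices to approximate $\mathcal E_0$ on locally constant functions.

For the ball, both forms vanish on constants. Apply Theorem 2.1 with $H_{s,0}=H_s$. ∎

### Proof of Theorem B

*Every network model has a filling with $\|\mathcal E-\mathcal E_0\|\le e_0$.* Replace each edge by a rotationally symmetric tube with the same resistance. At a leaf, let the tube begin with the shell $\{\rho\le|x|\le R_i\}$. Replace each interior vertex by a sphere with holes, and glue smoothly. Multiply the metric by $(1+j\chi)^{2/(n-2)}$, where $\chi\ge0$ is smooth and positive exactly in the interiors of the vertex regions. As $j\to\infty$, energy minimizers become constant on these regions. Hence $\mathcal E\to\mathcal E_0$ on locally constant functions, which suffices when $\rho$ is small.

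*Two families of spheres.* Let $\mathcal A$ consist of two spheres of radius $2$, with $a=1$ and $a=2$. Let $\mathcal B$ consist of $2^n$ spheres of radius $1$, of which $\binom nl$ have $a=1+l/2$, for $0\le l\le n$. The dimensions of the spaces of spherical harmonics have generating function $h(y)=(1+y)/(1-y)^{n-1}$, and
$$(1+y^2)\,h(y)=(1+y)^n\,h(y^2).$$
Thus $\mathcal A$ and $\mathcal B$ give the same multiset of numbers $a+k/R$, **provided $k=0$ is included**.

*The networks.* For $0\le j\le J$, take $j$ copies of $\mathcal A$, $J-j$ copies of $\mathcal B$, and $2^nJ$ auxiliary spheres with $R=\frac12$, $a=n$ and area $w'$. Pair each original sphere $\Sigma_i$ with its own auxiliary sphere. Join the two to a new vertex by conductances $a_iw_i$ and $a_iw'$. The locally constant function of mean zero supported on the pair has eigenvalue $a_i$. This supplies the missing term $k=0$.

The pairs and the unused auxiliary spheres form $d+1=2^nJ$ groups, with areas $W_0,\dots,W_d$. Join the groups to a central vertex, through the new vertex in the case of a pair, so that group $l$ has a small total conductance $x_lW_l$. A number $z$ satisfying
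$$\sum_l \frac{W_lx_l}{x_l-z}=0$$
is an eigenvalue, with eigenfunction $x_l/(x_l-z)$ on group $l$.

Set $x_0=\gamma$ and $x_l=\xi_l\gamma^{l+1}$, and require $\gamma^2,\dots,\gamma^{d+1}$ to be roots. At $\gamma=0$ the $l$-th equation becomes
$$S_l+\frac{W_l\xi_l}{\xi_l-1}=0,\qquad S_l=W_0+\dots+W_{l-1}.$$
This system has the nondegenerate solution $\xi_l=S_l/(S_l+W_l)$. The implicit function theorem solves it for one small $\gamma>0$ common to all $j$. The $J+1$ models are then isospectral.

As $\gamma\to0$, the last eigenfunctions tend to $(1,\dots,1,-S_l/W_l,0,\dots,0)$, so their squares are independent. The square of a pair eigenfunction is nonconstant on its pair, because the two areas differ, while all other squares are constant on that pair. This proves (H).

*A common splitting.* In each model, $H_s$ is a sum of boundedly many spaces of spherical harmonics and lines $\mathbb R\psi_l$. Their dimensions cut $\{1,\dots,\dim H_s\}$ into intervals. The common refinement of these partitions gives splittings with the same dimensions in all models. Apply Theorem 2.1 with a common $\lambda_0$. The $j$-th manifold has $2j+2^n(J-j)+2^nJ$ boundary components. ∎

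## 3. Tools

Let $\Phi$ be the fundamental solution of $-\Delta$, and also convolution with it. Write $\mathrm{Tay}_p^N$ for the Taylor polynomial of degree $N$ at $p$. For harmonic $v$,
$$\sup_{B(p,R)}|v-\mathrm{Tay}^N_pv|\le C2^{-N}\sup_{B(p,3R)}|v|.\tag{3.1}$$
A functional or bilinear form on harmonic functions has *order $N$ at $p$* if it depends only on $\mathrm{Tay}_p^N$. Its norm *on a ball* refers to the supremum norm on that ball.

### Realizing point interactions

For a small compactly supported potential $q$ and harmonic $v,v'$, put
$$\mathsf t_q(v,v')=\int q\,v\,(1+\Phi q)^{-1}v' .$$
Let $\mathcal P_K$ be the harmonic polynomials of degree at most $K$.

**Lemma 3.1.** *There is $C=C(n)$ such that, for $K\ge2$ and $\sigma\le K^{-CK}$, every symmetric form $T$ on $\mathcal P_K$ of norm at most $\sigma$ on $B(0,1)$ equals $\mathsf t_q|_{\mathcal P_K}$ for some $q\in C_c^\infty(B(0,1))$ with $\|q\|_{C^K}\le K^{CK}\sigma^{1/2}$. For fixed $\sigma$, $q$ depends continuously on $T$.*

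*Proof.* Here "bounded" means bounded by $K^{O(K)}$, in $C^K$ for functions. Bounded moments $\int V|x|^{2j}$, $0\le j\le K$, can be prescribed by a bounded radial $V$ supported in any fixed annulus. Indeed, multiply a fixed Gevrey bump by a polynomial in $|x|^2$; the inverse Gram matrix has norm at most $C^K$.

Take $V_1$ supported in $\{\frac18<|x|<\frac14\}$ and $V_2$ in $\{\frac34<|x|<1\}$, both with moments $(1,0,\dots,0)$. Then $V=V_1-V_2$ annihilates all polynomials of degree at most $2K$. Expanding $\Phi$ in spherical harmonics gives, for $v\in\mathcal P_K$,
$$\Phi(Vv)=0\ \text{ for }|x|\ge1,\qquad \Phi(Vv)\in v(0)\Phi+\mathcal P_K\ \text{ for }\tfrac14<|x|<\tfrac34.\tag{3.2}$$

Let $\mathsf B(q,q')$ be the symmetrization of the form $(v,v')\mapsto\int q'v'\,\Phi(qv)$. The form $\mathsf B(V,V)$ is rotation invariant, so it is scalar in each degree. It therefore equals $\int V_3vv'$ for a bounded radial $V_3$.

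There is a bounded radial $\beta$, supported in $\{\frac14<|x|<\frac34\}$, with $\int\beta|x|^{2j}=0$ for $0\le j\le K$ and $\int\beta\Phi=1$. In the variable $\varrho=|x|^2$, take the radial measure of $\beta$ proportional to the $(K+1)$-st derivative of a positive Gevrey bump. The normalization is possible because the $(K+1)$-st derivative of $\varrho^{1-n/2}$ has constant sign and is bounded away from zero on $(0,1)$.

For homogeneous harmonic polynomials $h_l$ of degrees $l\le K$, the function $q'=\beta\sum_l|x|^{-2l}h_l$ annihilates polynomials of degree at most $2K$. The functional $F(v)=\int q'\Phi v$ on $\mathcal P_K$ can be prescribed freely through the $h_l$. By (3.2), $\mathsf B(V,q')$ is the symmetrization of $v(0)F(v')$.

Now place rescaled copies of $V$ in disjoint balls centred at the points $p_j$ of a grid with $K+1$ points per direction and spacing $1/(4nK)$. Call their sum $q_0$. By (3.2), different balls do not interact in $\mathsf B(q_0,\cdot)$. Hence $\mathsf B(q_0,q_0)=\int q_2vv'$ for a bounded $q_2$. Lagrange interpolation writes any form as $\sum_jv(p_j)F_j(v')$, with $F_j$ depending boundedly on the form. We obtain a bounded linear map $R$ from symmetric forms to potentials that annihilate polynomials of degree at most $2K$, with $-2\mathsf B(q_0,RX)=X$.

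For $q=\gamma(q_0+RX)+\gamma^2q_2$, the Neumann series gives
$$\gamma^{-2}\mathsf t_q=X-\mathsf B(RX,RX)+O(\gamma K^{O(K)}),$$
with the remainder estimated in $C^1$ for $|X|\le1$. Take $\gamma^2=K^{C'K}\sigma$ with $C'$ large, and then take $C$ large. The contraction principle solves $\mathsf t_q=T$. ∎

**Lemma 3.2.** *Let $\sigma=e^{-\ell}$ be small, $e^{-\sqrt\ell}\le\rho\le1$, and $c>0$ harmonic on $B(p,2\rho)$. Let $T$ be a symmetric form of order at most $\ell/\log^4\ell$ at $p$, of norm at most $\sigma$ on $B(p,\rho)$, with $T(c,\cdot)=0$. Then there is $f\in C_c^\infty(B(p,\rho))$ such that $q=\Delta(c(1+f))/(c(1+f))$ satisfies*
$$\|q\|_\infty+\|f\|_{C^{\lfloor\log\ell\rfloor}}\le\sigma^{1/3},\qquad \|\mathsf t_q-T\|\le\sigma^{10}\ \text{ on }B(p,\rho).$$
*The potential depends continuously on $T$.*

We call this *inserting $T$*.

*Proof.* Rescale to $p=0$, $\rho=1$, $c(0)=1$. This costs factors $\sigma^{-o(1)}$. Put $K=\lceil\ell/\log^2\ell\rceil$ and $r_0=\exp(-20\log^2\ell)$. Then $K^{O(K)}=\sigma^{-o(1)}$, $r_0^K\le\sigma^{20}$, and $T$ has norm at most $\sigma^{1-o(1)}$ on $B(0,r_0)$.

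Lemma 3.1, rescaled, gives $q_1$ supported in $B(0,r_0)$, of size $\sigma^{1/2-o(1)}$ in $C^{\lfloor\log\ell\rfloor}$, with $\mathsf t_{q_1}=T$ on $\mathcal P_K$. Estimating Taylor remainders gives $\|\mathsf t_{q_1}-T\|\le\sigma^{19}$ on $B(0,\frac14)$.

Put $c_1=(1+\Phi q_1)^{-1}c$, so that $\Delta c_1=q_1c_1$. For $\frac12\le|x|\le1$,
$$c_1(x)-c(x)=-\mathsf t_{q_1}(c,\Phi(x-\cdot))=O(\sigma^{18})\quad\text{in }C^2 .$$
Take $cf=\chi(c_1-c)$, where $\chi$ is a fixed Gevrey cutoff in the unit ball, equal to $1$ on $B(0,\frac12)$. Then $q=q_1+O(\sigma^{17})$. ∎

### Interpolation with many constraints

The total number of constraints in the next lemma may greatly exceed $\dim V$.

**Lemma 3.3.** *Let $V$ be Euclidean of dimension $m\ge10r$, with $r\ge1$. Let $z_1,\dots,z_J\in[0,\frac12]$ be $\zeta$-separated, with $\zeta\le\frac12$. Let $C_j\subset V$ be subspaces of dimension at most $r$. There are a linear map $W:V\to\mathbb R^r$ and a holomorphic matrix function $F(z):\mathbb C^r\to V\otimes\mathbb C$ on $|z|<1$, real for real $z$, such that*
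$$WF(z)=\mathrm{Id},\qquad \operatorname{ran}F(z_j)\perp C_j,\qquad |W|+\sup|F|\le(m/\zeta)^{C}\zeta^{-CJr/m},$$
*where $C$ is absolute.*

*Proof.* Let the rows $w_1,\dots,w_r$ of $W$ be independent standard Gaussian vectors. Fix an index $a$, condition on the other rows, and let $V'$ be their orthogonal complement. On $V'$ define
$$\Theta=\Theta_1\cdots\Theta_J,\qquad\Theta_j(z)=\mathrm{Id}-P_j+\tfrac13(z-z_j)P_j,$$
where $P_j$ projects orthogonally onto $(\Theta_1\cdots\Theta_{j-1})(z_j)^{T}\operatorname{proj}_{V'}C_j$. Then $\operatorname{ran}\Theta(z_j)\perp C_j$, and $|\Theta(z)|\le1$ for $|z|\le2$.

Fix $|z|\le1$. Omitting the factor whose node is nearest to $z$ changes $\Theta(z)$ by rank at most $r$. It leaves a contraction with $|\det|\ge(\zeta/6)^{Jr}$, which has at most $m/2$ singular values below $\delta_0=(\zeta/6)^{2Jr/m}$. So $\Theta(z)$ has at least $m/2-2r\ge3$ singular values $\ge\delta_0$. For $u(z)=\Theta(z)^Tw_a$, it follows that
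$$\mathbb P(|u(z)|\le2\delta)\le C(\delta/\delta_0)^3.$$

With probability at least $1-1/m$ we have $|w_a|\le m$, and then $|u'|\le m$ on the unit disc. Take $\delta=\delta_0^3/(C'm^3)$ and a $(\delta/m)$-net of the disc. A union bound gives $\delta\le|u|\le m$ throughout the disc, with probability at least $1-2/m$. Hence some choice of $W$ works for all $a$ at once.

Put $\varphi=\bar u/|u|^2$. Use the Cauchy transform on the disc to solve $\bar\partial B=\varphi\otimes\bar\partial\varphi-\bar\partial\varphi\otimes\varphi$ with $B$ antisymmetric. Then $g=\varphi+Bu$ is holomorphic, $u\cdot g=1$, and $|g|\le(m/\delta)^C$. Take $\Theta g$ as the $a$-th column of $F$. Finally replace $F(z)$ by $\frac12(F(z)+\overline{F(\bar z)})$. ∎

### Compression

**Lemma 3.4.** *Consider $O(\lambda)$ Euclidean spaces $H_k$ of dimension $O(\lambda^{n-2})$, and let $r=2\lfloor\lambda^{n-7/5}\rfloor$, with $\lambda$ large. There is a linear map $\iota:\bigoplus H_k\to\mathbb R^{r/2}\oplus\mathbb R^{r/2}$, of norm $\sqrt2$ on each $H_k$, with the following property. For symmetric forms $y=(y_k)$ on the $H_k$ there is a symmetric form $\mathsf b(y)$ on $\mathbb R^r$, linear in $y$, such that*
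$$\mathsf b(y)(\iota\phi,\iota\psi)=y_k(\phi,\psi)\quad(\phi,\psi\in H_k),\qquad |\mathsf b(y)|\le C\lambda\max|y_k|.$$
*The form $\mathsf b(y)$ vanishes on each of the two summands $\mathbb R^{r/2}$.*

*Proof.* Embed all $H_k$ in one space $\mathbb R^d$ with $d=O(\lambda^{n-2})$, and extend $y_k$ by zero. Assign to the indices $k$ distinct pairs $(i_k,j_k)$ of positive integers of size $O(\sqrt\lambda)$. Divide each summand into slots $\mathbb R^d$. Let $\iota$ put $\phi\in H_k$ into slot $i_k$ of the first summand and slot $j_k$ of the second. Let $\mathsf b(y)$ pair these two slots by $y_k/2$. ∎

### Runge approximation

We use the three-ball inequality [ARRV]: if $(-\Delta+q)w=0$ in $B_{4R}$ and $R^2|q|\le1$, then
$$\|w\|_{L^2(B_{2R})}\le C\|w\|_{L^2(B_R)}^{\theta_0}\|w\|_{L^2(B_{4R})}^{1-\theta_0},$$
with $C$ and $\theta_0\in(0,1)$ depending only on $n$. A chain of $j$ balls gives the exponent $\theta_0^{\,j}$.

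On a shell of $t$-length at most $L$ where $q=0$, the regular and singular parts of $w$ have spherical $L^2$ norms that are log-convex in $t$. Smallness therefore propagates from one end to within unit distance of the other, with exponent $1/(CL)$ and constant $e^{CL}$.

We also use the following consequence of Young's inequality and the Hahn–Banach theorem.

**(Ru)** Suppose a functional on a space of solutions satisfies $|F(w)|\le M_0\|w\|_{L^2(X_1)}^\theta\|w\|_{L^2(X_2)}^{1-\theta}$, with $M_0\ge1$. For $0<\delta<1$ there is a functional $F'$ on $L^2(X_1)$, of norm at most $(M_0/\delta)^{1/\theta}$, with $|F(w)-F'(w)|\le\delta\|w\|_{L^2(X_2)}$.

## 4. The induction

### Parameters

Fix a sufficiently small $\varepsilon=\varepsilon(n)>0$, and let $\lambda_0$ be large. Put $L=\lambda_0^{15\varepsilon}$ and $\lambda_{-1}=0$. For $\nu\ge0$ put
$$\lambda_\nu=\lambda_0^{(1-\varepsilon)^{-\nu}},\quad t_\nu=1+2^{-\nu},\quad \omega_\nu=\exp(\lambda_\nu^{1-12\varepsilon}),\quad\kappa_\nu=\exp(\lambda_\nu^{1-13\varepsilon}).$$
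The amplitude transmitted at stage $\nu$ is $A_\nu(s)=\tau_\nu e^{-st_\nu}$. Here $\tau_0=\exp(-4\lambda_0^{1+\varepsilon/2})$, and $\tau_\nu$ is defined by requiring $A_\nu^2/\omega_\nu=A_{\nu-1}^2/\omega_{\nu-1}$ at $s=\lambda_{\nu-1}$. Set
$$Q_\nu(s)=\max\{e^{-Ls},A_0(s),\dots,A_\nu(s)\},\qquad \eta(s)=Q_\nu(s)^2/\omega_\nu\quad(\lambda_{\nu-1}<s\le\lambda_\nu).$$

Within stage $\nu$ we drop the index, except on $t_\nu$, and mark the previous stage by a minus sign. Put
$$\lambda^+=\lambda^{1+\varepsilon},\qquad N=\lambda^{1-1/(4n)},\qquad r=2\lfloor\lambda^{n-7/5}\rfloor .$$
Orders and degrees are rounded to integers. The symbol $o(1)$ refers to $\lambda_0\to\infty$, uniformly in $\nu$. We write $a\lesssim a'$ for $a\le\kappa^{o(1)}a'$. Thus $\lambda^C,e^{CL},e^{CN},\kappa_-\lesssim1$. Also $2^\nu\le(\log\lambda)^C$, and both $\omega_-$ and $\kappa^{(\log\lambda)^C}$ are $\omega^{o(1)}$.

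The definitions give $Q^2\le\omega\eta$ for $s\le\lambda$. For $\nu\ge1$ they also give
$$\lambda^{1-2\varepsilon}\le\log(1/\tau)\le5\lambda_-^{1+\varepsilon/2},\qquad Q_-\le e^{-st_{\nu-1}},\tag{4.1}$$
$$Q=A\ \text{ and }\ Q_-^2/\omega_-\le Q^2/\omega\quad(s\ge\lambda_-),\tag{4.2}$$
$$A\le \exp(-\lambda^{1-2\varepsilon})\,Q_-\quad(s\le\lambda_-/2).\tag{4.3}$$

### Reduction to finite matrices

Let $\mathfrak a$ be the model form in the variable $v=cu$. It is $\int_\Omega|\nabla v|^2$ plus boundary terms. For $\phi\in H_s$ let $v_\phi$ be the model eigenfunction in this variable. For a spherical harmonic of positive degree on $\Sigma_i$, $v_\phi=e^{-(s-a_i)t}\phi$. In estimates, $\phi$ and $\psi$ are unit vectors of $H_s$.

The substitution $v=c(1+f)u$ turns the Steklov problem for $(1+f)^{4/(n-2)}g$ into that of $\mathfrak a+\mathcal V$, where
$$\mathcal V(v,v')=\int qvv'+(\mathcal E-\mathcal E_0)(v/c,v'/c),\qquad q=\frac{\Delta(c(1+f))}{c(1+f)} .$$
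All forms $\mathcal V$ below have norm at most $\omega_0^{-1/5}$ on $\mathsf H=H^1(\Omega\cap\{t>\frac12\})$.

Call $\mu=s+j\eta(s)$ a *node over $s$*, and write $H_\mu=H_{s,j}$. Put $\mathfrak b_\mu=\mathfrak a+\mathcal V-\mu(\cdot,\cdot)_\Sigma$. Let $X_s\subset H^1(\Omega)$ consist of the functions whose trace on $\Sigma$ is orthogonal to $H_s$. Define:

* $G_\mu$, the inverse of $\mathfrak b_\mu$ on $X_s$;
* $U_\mu\phi$, the element of $v_\phi+X_s$ that is $\mathfrak b_\mu$-orthogonal to $X_s$;
* $Y_\mu(\phi,\psi)=\mathfrak b_\mu(U_\mu\phi,U_\mu\psi)$, a symmetric form on $H_s$.

For $\mathcal V=0$, the Green operator is
$$G^0_\mu=G_D+\sum_{s'\ne s}\ \sum_{\phi'}\frac{v_{\phi'}\otimes v_{\phi'}}{s'-\mu}.\tag{4.4}$$
Here $G_D$ has Dirichlet conditions on $\Sigma$, and $\phi'$ runs over an orthonormal basis for the eigenvalue $s'\ge0$. Distinct model eigenvalues are uniformly separated, and $\|v_{\phi'}\|_{\mathsf H}\le e^{CL-s'/3}$. So $G_\mu^0:\mathsf H^*\to\mathsf H$ has norm at most $e^{CL}$, uniformly in $\mu$. All three objects therefore exist:
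$$G_\mu=(1+G_\mu^0\mathcal V)^{-1}G_\mu^0,\quad U_\mu\phi=(1+G^0_\mu\mathcal V)^{-1}v_\phi,\quad Y_\mu(\phi,\psi)=(s-\mu)(\phi,\psi)+\mathcal V(U_\mu\phi,v_\psi).$$
If $q$ is supported in $\{t\ge t_\nu\}$ and $s\ge\lambda_0$, these formulas give
$$\|U_\mu\phi-v_\phi\|_{\mathsf H}\le s^Ce^{-st_\nu},\qquad|Y_\mu-(s-\mu)\mathrm{Id}|\le s^Ce^{-2st_\nu}.\tag{4.5}$$

Let $Y_\mu^*=\bigoplus_{\mu'}(\mu'-\mu)\mathrm{Id}_{H_{\mu'}}$, summed over the nodes over $s$. Suppose $|Y_\mu-Y_\mu^*|\le\eta(s)/100$. There is then a unique map $I_\mu:H_\mu\to H_s$ with $I_\mu\phi-\phi\perp H_\mu$ and $Y_\mu(I_\mu\phi,H_s\ominus H_\mu)=0$. It is within $1/50$ of the inclusion. For a form $B$ on $H_s$ write
$$B[\mu]=B(I_\mu\cdot,I_\mu\cdot),\qquad Z_\mu=Y_\mu[\mu].$$
If the Schur complement $Z_\mu$ vanishes, then $\mu$ is a Steklov eigenvalue of multiplicity at least $\dim H_\mu$. A change $B$ in $Y_\mu$, within the same range, produces the changes
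$$O(|B|/\eta)\ \text{ in }I_\mu,\qquad B[\mu]+O(|B|^2/\eta)\ \text{ in }Z_\mu.\tag{4.6}$$

### The effect of insertions

Insert forms $T_\alpha$ by Lemma 3.2, with a common bound $\sigma\le\omega_0^{-1/2}$. Assume that the balls $B(p_\alpha,2\rho_\alpha)\subset\{1<t<L+3\}$ are disjoint and that $q=0$ on them. On products of these balls, let $G^\sharp_\mu$ be the kernel of $G_\mu$, with $\Phi$ subtracted when the two balls coincide. It is harmonic in each variable.

Let $m_\phi$ be the supremum of $|U_\mu\phi|$ on these balls. Write $T_\alpha v=T_\alpha(v,\cdot)$, and use primes for the new quantities. Then
$$(Y'_\mu-Y_\mu)(\phi,\psi)=\sum_\alpha T_\alpha(U_\mu\phi,U_\mu\psi)-\sum_{\alpha,\alpha'}\langle T_\alpha U_\mu\phi,G^\sharp_\mu T_{\alpha'}U_\mu\psi\rangle+O(\sigma^{3-o(1)}m_\phi m_\psi),\tag{4.7}$$
and, in $\{1<t<L+3\}$ outside the balls,
$$U'_\mu\phi-U_\mu\phi=-\sum_\alpha G_\mu T_\alpha U_\mu\phi+O(\sigma^{2-o(1)}m_\phi).\tag{4.8}$$

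To see this, let $\tilde q=\sum q_\alpha$ be the added potential and $\mathsf t=\bigoplus q_\alpha(1+\Phi q_\alpha)^{-1}$. Then
$$\tilde q(1+G_\mu\tilde q)^{-1}=\mathsf t(1+G_\mu^\sharp\mathsf t)^{-1}.$$
In the Neumann series, $\mathsf t$ is paired only with harmonic functions, so Lemma 3.2 applies. The number of balls and the kernel bounds on the balls $B(p_\alpha,\rho_\alpha)$ are $\sigma^{-o(1)}$. This proves both formulas. The bound on $\tilde q$ also gives
$$\|U_\mu'\phi-U_\mu\phi\|_{\mathsf H}\le\sigma^{1/3-o(1)}m_\phi.\tag{4.9}$$

### The inductive statements

Put
$$D_0=\{L<t<L+1\},\quad D=\{L-1<t<L+3\},\quad O_\nu=\{1<t<t_\nu-2^{-\nu-2}\},$$
$$\mathcal F_\mu=\sup_{|\phi|=1}\big(\|U_\mu\phi-v_\phi\|_{L^2(O_\nu)}+\|U_\mu\phi\|_{L^2(D)}\big).$$

A *control* is a family $y=(y_\mu)$ of symmetric forms on the spaces $H_\mu$ with $s\le\lambda$. Put $|y|=\max|y_\mu|$. Let $y_s=\bigoplus y_\mu$ on $H_s$, with $y_s=0$ for $s>\lambda$.

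A *receiver* is a linear map $y\mapsto\mathcal M(y)$ whose values are sums of symmetric forms on the spaces $L^2(D_0\cap B_i)$. The $i$-th form must factor through the orthogonal projection onto a fixed space $\mathcal W_i\perp c$ of dimension at most $3r$. Write
$$\mathcal M_\mu(y)(\phi,\psi)=Q(s)^{-2}\mathcal M(y)(U_\mu\phi,U_\mu\psi).$$

The potential is **good at stage $\nu$** if:

* **(G1)** For $s\le\lambda$: $Z_\mu=0$ and $|Y_\mu-Y_\mu^*|\le\eta\sum_{0\le j\le\nu}\lambda_j^{-1/2}$.
* **(G2)** For $\lambda<s\le\lambda^+$: $|Y_\mu-(s-\mu)\mathrm{Id}|\le\lambda^{-3}Q^2/\omega$.
* **(G3)** For $s\le\lambda^+$: $\mathcal F_\mu\le\kappa Q$.
* **(G4)** Some receiver of norm at most $\kappa$ satisfies $\mathcal M_\mu(y)[\mu]=y_\mu$ for $s\le\lambda$.

It is **ready at stage $\nu$** if:

* **(R1)** For $s\le\lambda_-$: $|Z_\mu|\le Q^2/\omega^2$ and $|Y_\mu-Y_\mu^*|\le\eta\,(\lambda^{-1}+\sum_{0\le j<\nu}\lambda_j^{-1/2})$.
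* **(R2)** $|Y_\mu-(s-\mu)\mathrm{Id}|$ is at most $\lambda^{-2}Q^2/\omega$ for $\lambda_-<s\le\lambda$, and at most $\lambda^{-4}Q^2/\omega$ for $\lambda<s\le\lambda^+$.
* **(R3)** For $s\le\lambda^+$: $\mathcal F_\mu\lesssim Q$.
* **(R4)** Some receiver of norm at most $\kappa^{1/2}$ satisfies $|\mathcal M_\mu(y)-y_s|\le\lambda^{-4}|y|$ for $\lambda_-<s\le\lambda^+$. For $s\le\lambda_-$, with $\beta=\sqrt{\omega\eta}/Q\ge1$, it satisfies
$$|\mathcal M_\mu(y)[\mu]-y_\mu|\le\tfrac1{10}|y_s|+\lambda^{-4}|y|,\qquad|\mathcal M_\mu(y)|\le\beta\,(|y_s|+\lambda^{-4}|y|).$$

We prove three statements.

1. A ready potential can be made good by insertions in $\{L+1<t<L+2\}$ (§5).
2. Readiness at stage $0$ can be achieved by one insertion at depth $\lambda_0^{\varepsilon/2}$ in each $B_i$ (§6).
3. A potential that is good at stage $\nu-1$ can be made ready at stage $\nu$ by insertions at depth slightly greater than $t_\nu$ (§7).

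All insertion balls are disjoint. At stage $\nu$, the added $q$ and the added $f$ have size at most $\omega_\nu^{-1/4}$, in $L^\infty$ and in $C^{\lfloor(\log\lambda_\nu)/2\rfloor}$ respectively.

**These statements imply Theorem 2.1.** The sum $f$ converges in $C^\infty$ and is small in $C^m$ when $\lambda_0$ is large. In the limit, $Z_\mu=0$ for every node. The Dirichlet-to-Neumann operator differs from the model operator by at most $e^{CL}\|\mathcal V\|=o(1)$ on $L^2(\Sigma)$. By min–max, its nonzero spectrum consists of exactly $\dim H_s$ eigenvalues near each $s>0$. The nodes account for all of them.

## 5. From ready to good

In each $B_i$, fix in advance disjoint balls $B(p_\nu,2\rho_\nu)\subset\{L+1<t<L+2\}$ with $\rho_\nu=2^{-\nu}|p_\nu|/C$. Chains of $O(\nu+1)$ balls in $D$ lead from $B(p_\nu,\rho_\nu/3)$ to all of $D_0\cap B_i$. The resulting exponent is at least $(\log\lambda)^{-C}$.

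Apply (Ru), with $\delta=\kappa^{-10}$, to an orthonormal basis of $\mathcal W_i$ acting on solutions in $D$. Truncate the resulting functionals by (3.1) at order $\lambda^{1-13\varepsilon}(\log\lambda)^C$. Then compose them with
$$\pi_pv=v-\frac{v(p)}{c(p)}\,c,\qquad p=p_\nu .$$
The last operation causes an error $\lesssim\kappa^{-10}\|v\|_{L^2(D)}$. Indeed, the solution $c(1+f)$ equals $c$ on $D_0$ and near $p$, and $\mathcal W_i\perp c$.

This replaces $\mathcal M(y)$ by forms at the points $p_\nu$ that annihilate $c$ and have norm at most $\omega^{o(1)}|y|$. For $|y|\le C/\omega$, insert them with a fixed $\sigma=\omega^{-1+o(1)}$. By (R3) and (4.7),
$$Y_\mu'-Y_\mu=Q^2\big(\mathcal M_\mu(y)+O(\lambda^{-4}/\omega)\big)\qquad(s\le\lambda^+),\tag{5.1}$$
and the left side is continuous in $y$.

Take $y=y^0+y^1$ with $|y^1|\le1/(\lambda\omega)$. Here $y^0_\mu=Q^{-2}(\mu-s)\mathrm{Id}$ for $\lambda_-<s\le\lambda$, and $y^0_\mu=0$ otherwise.

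* For $\lambda_-<s\le\lambda$, (R2), (R4) and (5.1) give $Y'_\mu=Y_\mu^*+Q^2y_s^1+O(\lambda^{-2}\eta)$.
* For $s\le\lambda_-$, (R4) gives $|Y_\mu'-Y_\mu|\le C\eta/(\lambda\beta)$. The quadratic error in (4.6) is therefore $O(\lambda^{-2}Q^2/\omega)$.

In both cases
$$|Q^{-2}Z'_\mu-y_\mu^1|\le\frac1{2\lambda\omega}.$$
So the continuous map $y^1\mapsto(y^1_\mu-Q^{-2}Z'_\mu)_\mu$ preserves the ball of radius $1/(\lambda\omega)$. At a Brouwer fixed point, every $Z'_\mu$ with $s\le\lambda$ vanishes. Together with the two estimates above, this gives (G1).

Condition (G2) follows from (R2), (R4) and (5.1). By (4.9), $U_\mu\phi$ changes by at most $\omega^{-1/4}Q$, which gives (G3).

For $s\le\lambda_-$, the map $I_\mu$ changes by $O(1/(\lambda\beta))$. For $\lambda_-<s\le\lambda$, it is within $O(1/\lambda)$ of the inclusion. Hence, for the new potential, the linear map $y\mapsto(\mathcal M_\mu(y)[\mu])_\mu$ is within $\frac12$ of the identity. Composing $\mathcal M$ with its inverse gives (G4). ∎

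## 6. Readiness at stage zero

We first take $\mathcal E=\mathcal E_0$. Put $L_1=\lambda^{\varepsilon/2}$, so that $\tau=e^{-4\lambda L_1}$. Define $s_*$ by $e^{-Ls_*}=A(s_*)$. Then $s_*=4\lambda L_1/(L-2)$, so $N=o(s_*)$ and $e^{Cs_*}\lesssim1$. Considering $s\le2s_*$ and $s>2s_*$ separately shows that $\|v_\phi\|_{L^2(D)}\lesssim Q(s)$. We work in each $B_i$.

**Low eigenvalues.** Apply Lemma 3.4 to the spaces of spherical harmonics with $k\ge1$ and $s\le s_*$, obtaining $\iota^{\rm lo}$ and $\mathsf b^{\rm lo}$. There is a map $R^{\rm lo}:L^2(D_0\cap B_i)\to\mathbb R^r$ of norm $\lesssim1$ with $R^{\rm lo}v_\phi=Q(s)\iota^{\rm lo}\phi$ in these degrees, which vanishes in all other degrees. The first part of the receiver is $\mathsf b^{\rm lo}(y)(R^{\rm lo}\cdot,R^{\rm lo}\cdot)$.

For the locally constant eigenfunctions, use the flux of $v/c$ through a sphere in $B_i$. On harmonic functions this is represented by a radial element of $L^2(D_0\cap B_i)$ of norm at most $e^{CL}$. It annihilates $c$ and all positive degrees. Its value on $v_{\psi_l}$ is $s\,w_i\psi_l|_{\Sigma_i}$. By (H), linear combinations of the squares of these fluxes produce arbitrary diagonal forms on the $\psi_l$ in all $H_s$ simultaneously. This is the second part of the receiver.

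**High eigenvalues.** Apply Lemma 3.4 to the spaces with $s_*<s\le\lambda$, obtaining $\iota$ and $\mathsf b$. Extend $\iota$ by zero to all other eigenfunctions. Since $r=o(N^{n-1})$, there is an isometric embedding
$$P:\mathbb R^{r/2}\oplus\mathbb R^{r/2}\to\ker R^{\rm lo}\subset L^2(D_0\cap B_i)$$
whose image consists of harmonic polynomials with degrees in $[1,N]$, odd on the first summand and even on the second. The third part of the receiver is $\mathsf b(y)(P^*\cdot,P^*\cdot)$. By parity, it vanishes on every pair $v_\phi,v_\psi$ with $\phi,\psi\in H_s$.

It remains to arrange that, for $s\le\lambda^+$,
$$\begin{aligned}
Y_\mu&=(s-\mu)\mathrm{Id}+O(\omega^{-5}A^2),\\
U_\mu\phi&=v_\phi+O(\omega^{-5}A)&&\text{on }O_0,\\
U_\mu\phi&=v_\phi+A\,P\iota\phi+O(\omega^{-5}A)&&\text{on }D.
\end{aligned}\tag{6.1}$$
The stated orthogonality properties then give (R2)–(R4), and (R1) is empty.

Take $p$ at depth $L_1$ and $\rho=|p|/4$. Let $\mathcal S$ be the span of the solid harmonics $|x|^kY_k$ and $|x|^{2-n-k}Y_k$ with $k\le20\lambda$, normed by the supremum on $\{|t-L_1|\le1\}$. The supremum on $\{|t-L_1|\le2\}$ is larger by a factor at most $e^{C\lambda}$. The three-ball inequality and (3.1) therefore give
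$$\|v\|\le e^{C\lambda}\sup_{B(p,\rho/3)}|\mathrm{Tay}_p^{C'\lambda}v|\qquad(v\in\mathcal S).$$
So any functional on $\mathcal S$ extends to one of order $O(\lambda)$ at $p$, with a loss $e^{C\lambda}$ in norm on $B(p,\rho)$.

Use this to choose two $\mathbb R^r$-valued functionals $E$ and $F$.

* $E(v_\phi)=e^{-2s}\iota\phi$ on regular harmonics of positive degree. On radial and singular harmonics in $\mathcal S$, $E=0$. Its norm is at most $e^{\lambda L_1+C\lambda}$.
* $F=0$ on regular and radial harmonics in $\mathcal S$. On singular harmonics it is chosen so that, for $e\in\mathbb R^r$, the Taylor polynomial of $\Phi(e\cdot F)$ at the origin of degree $20\lambda$ is $-Pe$. The spherical harmonic expansion of $\Phi$ shows that this is possible with norm at most $e^{CNL+C\lambda}\le e^{C'\lambda}$.

In the model, $G_\mu^0-\Phi$ is a sum of products of regular or radial harmonics. So is $\Phi(x-x')$ as a function of $x'$ near $p$, when $x\in O_0$. The terms of degree above $20\lambda$ contribute $O(e^{-\lambda L_1})$ after $F$ is applied. Up to this error, for $|e|\le1$, the field $G^0_\mu(e\cdot F)$ is $0$ on $O_0$ and $-Pe$ on $D$, and $\langle F,G^\sharp_\mu F\rangle=0$.

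Insert
$$T(v,v')=\tau\big(E(v)\cdot F(v')+F(v)\cdot E(v')\big),\qquad\sigma=e^{-2.9\lambda L_1}.$$
For $s<10\lambda$ we have $F(v_\phi)=0$, $Tv_\phi=A\,\iota\phi\cdot F$ and $m_\phi\lesssim e^{-2s}$. Thus (4.7) and (4.8) give (6.1). For $s\ge10\lambda$ we have $m_\phi\le e^{-0.9sL_1}\le\omega^{-10}A$, and (6.1) again follows.

Readiness involves only finitely many nodes, and its inequalities hold with room to spare. It persists when $\|\mathcal E-\mathcal E_0\|\le e_0$, for a sufficiently small $e_0\le\omega_0^{-1}$. This fixes $e_0$. ∎

## 7. From good to ready

Let $\nu\ge1$, and suppose the potential is good at stage $\nu-1$. Throughout this section $s\le\lambda^+$. Put $Q_*=Q_-+\omega^{-10}A$. Use (G3) up to $(\lambda_-)^+$, and (4.1) and (4.5) beyond it. They give
$$\|U_\mu\phi-v_\phi\|_{L^2(O_{\nu-1})}+\|U_\mu\phi\|_{L^2(D)}\lesssim Q_*.\tag{7.1}$$
Likewise, $|Y_\mu-(s-\mu)\mathrm{Id}|\le\omega^{-10}A^2$ for $s>(\lambda_-)^+$. Note that $(\lambda_-)^+<\lambda$.

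The ratio $A/Q_-$ is increasing. Redefine $s_*\in(\lambda_-/2,\lambda_-)$ by $A(s_*)=\kappa^{1/10}Q_-(s_*)$. In each $B_i$, apply Lemma 3.4 to the spaces of spherical harmonics with $s_*<s\le\lambda$. Call the results $\iota_i$ and $\mathsf b_i$, and extend $\iota_i$ by zero.

### Step 1. Sampling

Put $h=\lambda^{-10\varepsilon}$ and $N'=\lambda^{1-8\varepsilon}$. Choose a maximal $h$-separated set of points $p_\alpha$ on $\{t=t_\nu+h\}$. Partition $\{t=t_\nu\}$ into cells $K_\alpha\subset B(p_\alpha,C_1h)$.

Choose $\rho=h/C$ so that the balls $B(p_\alpha,2\rho)$ are disjoint and lie in $\{t>t_\nu+h/2\}$. Put $B_\alpha^+=B(p_\alpha,3C_1h)$. Call $\alpha,\alpha'$ *near* if their points lie in the same $B_i$ at distance at most $10C_1h$, and *far* otherwise. All these balls lie well inside $O_{\nu-1}$, where $q=0$.

Let $\Delta_S$ be the angular Laplacian and $X=a_i-\partial_t$. Both preserve harmonic functions, and $Xv_\phi=sv_\phi$ in positive degrees. There is an $\mathbb R^r$-valued finite sum $\chi_i$ of spherical harmonics, bounded by $\lambda^C$, with
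$$\int_{\{t=t_\nu\}\cap B_i}(\Delta_Sv_\phi)\chi_i=e^{-st_\nu}\iota_i\phi .$$
Define
$$E_\alpha(v)=\int_{K_\alpha}\mathrm{Tay}^{N'}_{p_\alpha}(\Delta_Sv)\,\chi_i .$$
Its norm is $\lesssim1$ on $B^+_\alpha$ and at most $C^{N'}$ on $B(p_\alpha,\rho)$. Since $\lambda^+h=o(N')$, (3.1) gives
$$|E_\alpha(v_\phi)|\le\lambda^Ce^{-st_\nu},\qquad\sum_{p_\alpha\in B_i}E_\alpha(v_\phi)=e^{-st_\nu}\big(\iota_i\phi+O(\omega^{-1})\big).\tag{7.2}$$

### Step 2. Choosing the emitted multipoles

Let $V_\alpha$ be the space of functionals of order $N$ at $p_\alpha$ that annihilate the two radial harmonic functions. Give it the norm dual to $L^2(B(p_\alpha,\rho))$. Its dimension is at least $\lambda^{n-5/4}$. Put $\zeta=\exp(-\lambda^{9\varepsilon})$.

Order the indices $\alpha$. We choose $W_\alpha$ and $F_\alpha(z)$ successively by Lemma 3.3, with interpolation points $z_s=\zeta s$. Write
$$J_\alpha(\phi)=\tau F_\alpha(z_s)E_\alpha(v_\phi)\in V_\alpha\qquad(\phi\in H_s).$$
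For each node $\mu$ over $s$, we require the range of $F_\alpha(z_s)$ to annihilate:

* **(a)** $U_\mu\phi$, for all $\phi\in H_s$;
* **(b)** $\sum G_\mu J_{\alpha'}(\phi)$, summed over $\alpha'<\alpha$ far from $\alpha$, for all $\phi\in H_s$;
* **(c)** $G_\mu w$, for all $w$ in the spaces $\mathcal W_i^-$ of the previous receiver $\mathcal M^-$.

These functions are harmonic near $p_\alpha$. They impose $O((\lambda^+)^{n-2}+r_-)\le r$ conditions at each of $O(\lambda^+)$ points, which are $\zeta/C$-separated. Hence
$$|W_\alpha|+\sup|F_\alpha|\le\exp(C\lambda^{17/20+10\varepsilon})\le e^N .$$

Expand $F_\alpha(z)=\sum_jF_{\alpha,j}z^j$, and regard each coefficient as an $\mathbb R^r$-valued functional. Truncating at $j=N'$ changes $F_\alpha(z_s)$ by at most $\tau^{10}$. Put $E_{\alpha,j}=E_\alpha\circ(\zeta X)^j$ for $j\le N'$. By derivative estimates for harmonic functions and the smallness of $\zeta$, these satisfy the same two norm bounds as $E_\alpha$. Define
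$$T_\alpha(v,v')=\tau\sum_{j\le N'}\big(E_{\alpha,j}(v)\cdot F_{\alpha,j}(v')+F_{\alpha,j}(v)\cdot E_{\alpha,j}(v')\big).$$
This form has order $O(N')$ and norm at most $\tau C^{N'}$ on $B(p_\alpha,\rho)$. It annihilates radial harmonic functions.

Put $\xi=e^{-sh/2}+e^{st_\nu}Q_*\le3$. By (4.1), $\xi\le\omega^{-20}$ for $s\ge\lambda_-/2$. With (4.3), this gives $A\xi\le\omega^{-20}Q$ for all $s$ under consideration.

The position of $B(p_\alpha,\rho)$ and (7.1) give
$$|F_{\alpha,j}(U_\mu\phi)|\lesssim e^{-st_\nu}\xi,\qquad|E_{\alpha,j}(U_\mu\phi)-z_s^jE_\alpha(v_\phi)|\lesssim Q_* .$$
Consequently,
$$\|T_\alpha U_\mu\phi-J_\alpha(\phi)\|\lesssim A\xi\ \text{ on }B_\alpha^+,\qquad|T_\alpha(U_\mu\phi,U_\mu\psi)|\lesssim QA\xi.\tag{7.3}$$
The second estimate uses (a).

By (b) and the symmetry of $G_\mu$, the sum of $\langle J_\alpha(\phi),G_\mu J_{\alpha'}(\psi)\rangle$ over far pairs is zero. For a far pair, the kernel is $\lesssim1$ on $B_\alpha^+\times B_{\alpha'}^+$. So the linear terms and the far pairs contribute $O(\omega^{-10}Q^2)$ to (4.7).

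### Step 3. Cancelling the near pairs

In (4.4), retain only the eigenvalues $s'\le\lambda_-/4$ and replace $\mu$ by a complex variable $z$. Call the result $G^0(z)$. Then
$$G(z)=(1+G^0(z)\mathcal V)^{-1}G^0(z)$$
is holomorphic and bounded by $e^{CL}$ for $|z|\ge\lambda_-/3$. For $s\ge\lambda_-/2$ we have $G_\mu-G(s)=O(e^{-\lambda_-/10})$.

Expand $G(z)$ in the disc with centre $\lambda^+$ and radius $\lambda^+-\lambda_-/3$. Since $\lambda_-/\lambda^+=\lambda^{-2\varepsilon}$, we obtain, for $\lambda_-/2\le s\le\lambda^+$,
$$G_\mu^\sharp=\sum_{j\le\lambda^{1-5\varepsilon}}(1-s/\lambda^+)^jG_j+O\big(\exp(-\lambda^{1-7\varepsilon}/7)\big).\tag{7.4}$$
The kernels $G_j$ on products of the balls $B(p_\alpha,\rho)$ are harmonic, independent of $s$, and $\lesssim2^j$.

Put $N''=\lambda^{1-4\varepsilon}$. Let $C_\alpha$ be the symmetrization of
$$(v,v')\longmapsto\sum_{\alpha'\text{ near }\alpha}\ \sum_{j\le\lambda^{1-5\varepsilon}}\Big\langle T_\alpha(1-X/\lambda^+)^jv,\ G_j\,T_{\alpha'}\mathrm{Tay}^{N''}_{p_\alpha}\pi_{p_\alpha}v'\Big\rangle .$$
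This form has order $N''$ at $p_\alpha$, annihilates $c$, and has norm at most $\tau^2\exp(\lambda^{1-3\varepsilon})$ on $B(p_\alpha,\rho)$. We claim that
$$\sum_\alpha C_\alpha(U_\mu\phi,U_\mu\psi)=\sum_{\text{near pairs}}\langle T_\alpha U_\mu\phi,G_\mu^\sharp T_{\alpha'}U_\mu\psi\rangle+O(\omega^{-10}Q^2).\tag{7.5}$$

For $s<\lambda_-/2$, both sums are at most $\exp(C\lambda^{1-3\varepsilon})A^2$, and (4.3) applies.

For $s\ge\lambda_-/2$, (4.1) gives $e^{st_\nu}Q_*\le2\exp(-\lambda^{1-2\varepsilon})$. By (7.1), we may therefore replace $U_\mu\phi,U_\mu\psi$ by $v_\phi,v_\psi$ on both sides. Then $X$ acts as multiplication by $s$. Removing the Taylor truncation costs at most $2^{-N''}\exp(C\lambda^{1-5\varepsilon})A^2$. The map $\pi_{p_\alpha}$ then has no effect, since $T_{\alpha'}c=0$. The remainder in (7.4) costs at most $C^{N'}\exp(-\lambda^{1-7\varepsilon}/7)A^2$. This proves (7.5).

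Now insert the forms $T_\alpha+C_\alpha$. By (4.1), Lemma 3.2 applies with $\sigma=\tau\exp(\lambda^{1-3\varepsilon})=\tau^{1-o(1)}$. Also $m_\phi\lesssim e^{-st_\nu}$. Equations (4.7), (4.8), (7.3) and (7.5) give
$$|Y_\mu'-Y_\mu|\le\omega^{-5}Q^2,\tag{7.6}$$
$$U_\mu'\phi=U_\mu\phi-\sum_\alpha G_\mu J_\alpha(\phi)+O(\omega^{-5}Q)\quad\text{on }O_\nu\cup D.\tag{7.7}$$
Together with the previous stage, (4.2) and (4.6), these prove (R1)–(R3).

### Step 4. Reading the transmitted signal

Fix $i$. Consider solutions $w$ of the equation with the old potential in $B_i\cap\{1<t<L+1\}$, away from the points $p_\alpha$, that have singular parts $\Phi\mathsf m_\alpha$ with $\mathsf m_\alpha\in V_\alpha$. Let $\Omega'$ be this shell with the balls $B(p_\alpha,\rho/2)$ removed. Green's formula bounds $|\mathsf m_\alpha|$ by $e^{CN}$ times the $L^2$ norm of $w$ on $\{\rho<|x-p_\alpha|<2\rho\}$.

To reach that annulus from $D_0$, cross the two long shells on which $q=0$, and use a bounded chain of balls near depth $\lambda_0^{\varepsilon/2}$ between them. Then approach $p_\alpha$ from the deeper side by a chain of $O(\log(1/h))$ balls. This gives
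$$|\mathsf m_\alpha|\le e^{CN}\|w\|_{L^2(D_0\cap B_i)}^\theta\|w\|^{1-\theta}_{L^2(\Omega')},\qquad\theta\ge\lambda^{-C_2\varepsilon},$$
where $C_2$ depends only on $n$. We take $\varepsilon$ so small that $N/\theta\le\lambda^{1-14\varepsilon}$.

Apply (Ru) to $w\mapsto-\sum_{p_\alpha\in B_i}W_\alpha\mathsf m_\alpha$, with $\delta=e^{-C'N}$ and $C'$ large. We obtain a map $\mathcal R_i:L^2(D_0\cap B_i)\to\mathbb R^r$ of norm $\lesssim1$, independent of $\mu$. Testing on the solution $c(1+f)$ shows that $|\mathcal R_ic|\le\delta e^{CL}$. After projecting, we may assume $\mathcal R_ic=0$.

The field $\sum G_\mu J_\alpha(\phi)$ has norm at most $e^{CN}A$ on $\Omega'$. For $s>s_*$ we have $Q=A$ and $Q_*\le2\kappa^{-1/10}A$. Since $W_\alpha F_\alpha=\mathrm{Id}$, equations (7.1), (7.2) and (7.7) give
$$\mathcal R_iU'_\mu\phi=A\big(\iota_i\phi+O(\lambda^{-10})\big)\qquad(s_*<s\le\lambda^+).$$
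Define $\mathcal N(y)=\sum_i\mathsf b_i(y)(\mathcal R_i\cdot,\mathcal R_i\cdot)$. For the new potential,
$$|\mathcal N_\mu(y)-y_s|\le\lambda^{-5}|y|\quad(s>s_*),\qquad|\mathcal N_\mu(y)|\lesssim|y|\quad(s\le s_*).\tag{7.8}$$

### Step 5. Combining the receivers

Define a control $y^\flat$ for the previous stage by
$$y_\mu^\flat=(Q/Q_-)^2\big(y_\mu-\mathcal N_\mu(y)[\mu]\big)\quad(s\le s_*),\qquad y_\mu^\flat=0\quad(s_*<s\le\lambda_-).$$
Then $|y^\flat|\lesssim\kappa^{1/5}|y|$. Set
$$\mathcal M(y)=\mathcal N(y)+\mathcal M^-(y^\flat).$$
This is a receiver of norm at most $\kappa^{1/2}$, since $r+3r_-\le3r$.

Let $\mathcal K_\mu=Q^{-2}\mathcal M^-(y^\flat)(U'_\mu\cdot,U'_\mu\cdot)$. By (c) and (7.7), the projection of $U'_\mu\phi-U_\mu\phi$ onto $\mathcal W_i^-$ is $O(\omega^{-5}Q)$. By (7.6), $I_\mu$ has changed by $O(\omega^{-4})$ for $s\le\lambda_-$. The previous (G4) and (7.1) therefore give
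$$\mathcal K_\mu[\mu]=(Q_-/Q)^2y_\mu^\flat+O(\omega^{-1}|y|)\qquad(s\le\lambda_-),\tag{7.9}$$
$$|\mathcal K_\mu|\le\big(\kappa(Q_-/Q)^2+\omega^{-1}\big)|y|\qquad(s\le\lambda^+).\tag{7.10}$$

We check the three estimates in (R4).

* For $s>\lambda_-$, we have $(Q_-/Q)^2\le\omega_-/\omega$. The first estimate follows from (7.8) and (7.10).
* For $s\le s_*$, (7.9) gives $\mathcal M_\mu(y)[\mu]=y_\mu+O(\omega^{-1}|y|)$. For $s_*<s\le\lambda_-$, use (7.8), (7.9) and $|y_s[\mu]-y_\mu|\le|y_s|/10$. This proves the second estimate.
* For $s\le\lambda_-$, the inequality $Q_-^2\le\omega_-\eta$ gives $Q_-/Q\le\beta(\omega_-/\omega)^{1/2}$. Hence $|\mathcal K_\mu|\le\lambda^{-5}\beta|y|$. It also gives $\beta\ge\omega^{1/3}$ for $s\le s_*$. The third estimate now follows from (7.8).

The potential is ready at stage $\nu$. This completes the induction and proves Theorem 2.1, and with it Theorems A and B. ∎
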